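\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,total={6in,8in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\RCD}{RCD}

\begin{document}
\title{Uhlenbeck compactness for $G_2$-structures with bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a compactness theorem for $G_2$-structures that assumes a bound on the torsion and no bound on any curvature. A non-collapsed sequence of $G_2$-structures with bounded diameter, and with torsion bounded in $L^p$ for some $p>7$, subconverges modulo diffeomorphisms away from a closed set of codimension at least four. A pointwise bound on the torsion also gives Bishop--Gromov volume comparison up to a universal constant, and an existence criterion for torsion-free $G_2$-structures. These results follow from an extension of the Cheeger--Naber codimension four theorem to metrics whose Ricci tensor is bounded only in $W^{-1,p}$. The main tool is a gauge transformation of the tangent bundle that removes the Ricci term from the Bochner formula.
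\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to prove an analogue for $G_2$-structures of Uhlenbeck's compactness theorem \cite{Uh}. A $G_2$-structure $\varphi$ on a $7$-manifold determines a metric $g$, and its torsion $T$ measures $\nabla\varphi$. Grigorian \cite{Gr} treats $T$ as the connection of a non-associative gauge theory. For a fixed metric he finds a Coulomb gauge, $\dv T=0$, when $T$ is small in a Sobolev norm. He suggests that analogues of Uhlenbeck compactness may follow, and stresses that the underlying problem is to find metrics with holonomy $G_2$. For that problem the metric has to vary, and three questions arise.
\begin{enumerate}
\item How can a sequence of $G_2$-structures with bounded torsion degenerate?
\item Does the torsion alone control the geometry and topology of the manifold?
\item When does small torsion imply that a torsion-free $G_2$-structure exists?
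\end{enumerate}

The difficulty is that the Ricci curvature depends on $\nabla T$. On a flat torus, for example, the structures $e^{3f_k}\varphi_0$ with $f_k=k^{-3/2}\sin kx_1$ have torsion tending uniformly to zero, while the negative part of the Ricci curvature is unbounded in $L^1$. Earlier results therefore assume more. Lotay and Wei \cite[Theorem 7.1]{LW} bound the curvature, the torsion, all their derivatives, and the injectivity radius. Li, Ma and Zheng \cite{LMZ} treat Laplacian solitons. Ammann and Sprouse \cite{AS} study almost parallel spinors under a sectional curvature bound. The theory of Anderson, Cheeger, Colding and Naber \cite{An,CC,CN} has been extended to integral \cite{PW,TZ}, Bakry--\'Emery \cite{ZZ2} and Kato \cite{CMT} bounds on the Ricci curvature, but a torsion bound gives none of these.

Below, manifolds are connected and $V(x,r)$ is the volume of the ball $B(x,r)$. The main result is the following.

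\begin{thmalpha}\label{A}
Let $7<p<\infty$, and let $(M_i,\varphi_i)$ be closed $7$-manifolds with smooth $G_2$-structures. Suppose that, for positive constants $\Lambda,D,v$,
\[
\|T_i\|_{L^p}\le\Lambda,\qquad \diam M_i\le D,\qquad V(x,r)\ge vr^7\quad(x\in M_i,\ r\le1).
\]
Then a subsequence converges in the Gromov--Hausdorff sense to a compact metric space $X$, and there is a closed set $S\subset X$ of Hausdorff dimension at most $3$ with the following properties.
\begin{enumerate}
\item $X\setminus S$ is a $7$-manifold with a $G_2$-structure $\varphi$ of class $W^{1,p}_{loc}$. Its volume is the limit of the volumes of the $M_i$.
\item Modulo diffeomorphisms, $\varphi_i\to\varphi$ on $X\setminus S$, weakly in $W^{1,p}_{loc}$ and in $C^\alpha_{loc}$ for $\alpha<1-7/p$.
\item If $\|T_i\|_{L^1}\to0$, then $\varphi$ is smooth and torsion-free.
\end{enumerate}
\end{thmalpha}

Dimension $3$ is attained by Joyce's degenerations to flat orbifolds \cite{Jo}. When the torsion is bounded pointwise, much remains true with no assumption on volumes.

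\begin{thmalpha}\label{B}
There are universal constants $C,c>0$ such that every $G_2$-structure with $|T|\le\Lambda$ on a closed $7$-manifold $M$ satisfies
\[
\frac{V(x,R)}{R^7}\le Ce^{C\Lambda R}\,\frac{V(x,r)}{r^7}\qquad(0<r\le R).
\]
The class with $|T|\le\Lambda$ and $\diam\le D$ is Gromov--Hausdorff precompact, and Theorem \ref{A} applies to any sequence in it whose total volume is bounded away from zero. If $\Lambda\diam M\le c$, then $\pi_1(M)$ is virtually nilpotent.
\end{thmalpha}

When $d\varphi=0$, the scalar curvature is a negative multiple of $|T|^2$ \cite{Br}. For closed $G_2$-structures, Theorem \ref{B} therefore needs only a lower bound on the \emph{scalar} curvature. For the third question we have the next result, in which $\omega_n$ is the volume of the Euclidean unit ball.

\begin{thmalpha}\label{C}
There is a universal $\kappa>0$ such that for all $D,\e>0$ there is $\delta>0$ with the following property. Suppose a $G_2$-structure $\varphi$ on a closed $7$-manifold $M$ satisfies
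\[
|T|\le\kappa,\qquad \inf_xV(x,1)\ge(1-\kappa)\omega_7,\qquad\diam M\le D,\qquad\|T\|_{L^2}\le\delta.
\]
Then $M$ carries a smooth torsion-free $G_2$-structure $\tilde\varphi$ with $|\tilde\varphi-\varphi|\le\e$.
\end{thmalpha}

In contrast with Joyce's existence theorem \cite{Jo}, $\varphi$ need not be closed, and neither curvature nor injectivity radius is bounded. On the other hand, $\delta$ is not effective, so Theorem \ref{C} does not replace that theorem in gluing constructions.

The only property of $G_2$-structures that the analysis uses is that $\Ric$ is a divergence plus a term quadratic in $T$. Theorem \ref{A} is deduced from the following Riemannian statement.

\begin{thmalpha}\label{D}
Let $4\le n<p<\infty$. Let $(M_i,g_i)$ be closed oriented $n$-manifolds with $\diam M_i\le D$ and $V(x,r)\ge vr^n$ for all $x$ and $r\le1$. Suppose there are smooth tensors $\mathcal A_i,\mathcal B_i$ with
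\[
\Ric_{g_i}=\dv\mathcal A_i+\mathcal B_i,\qquad\|\mathcal A_i\|_{L^p}+\|\mathcal B_i\|_{L^{p/2}}\le\Lambda.
\]
Then a subsequence converges in the Gromov--Hausdorff sense to a compact metric space $X$. Outside a closed set $S$ of Hausdorff dimension at most $n-4$, $X$ is a manifold with a $W^{1,p}_{loc}$ metric $g$. Modulo diffeomorphisms, $g_i\to g$ there weakly in $W^{1,p}_{loc}$, and the total volumes converge.
\end{thmalpha}

The case $\mathcal A=0$ is an integral Ricci bound. The case $\mathcal A_{cab}=-g_{ca}\nabla_bf$ covers Bakry--\'Emery bounds with Lipschitz potential.

The paper is organized as follows. Section \ref{sG} contains the main new step. We solve a linear elliptic system for a gauge transformation of $TM$, and obtain a metric $G$, uniformly close to $g$, for which $G(\nabla u,\nabla u)$ satisfies a pointwise Bochner inequality with no curvature term. Scalar correction factors were used by Zhang and Zhu \cite{ZZ1} and by Carron \cite{Ca}, and the matrix factor is in the spirit of Rivi\`ere \cite{Ri}. The Ricci term was integrated by parts, along the K\"ahler--Ricci flow, by Tian and Q.~S.~Zhang \cite{TQ}.

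In Section \ref{sH} we deduce heat kernel bounds by the method of Li and Yau \cite{LY}, and volume comparison from the entropy studied by Ni \cite{Ni}. In Section \ref{sL} we show that blow-up limits are non-collapsed $\RCD(0,n)$ spaces, following the strategy of \cite{CMT}, and prove $\e$-regularity by Anderson's argument \cite{An}. Section \ref{sS} proves Theorem \ref{D} by the slicing scheme of Cheeger and Naber \cite{CN}. There we replace their transformation theorem by a direct argument with heat kernel averages of Gram matrices; related monotone averages appear in \cite{CJN}. Section \ref{s2} specializes to $G_2$-structures. The Appendix states the results that are quoted.

\section{Bochner gauge}\label{sG}

Let $(M,g)$ be closed, of dimension $n\ge4$. Write $\Delta=\operatorname{tr}\nabla^2$ and $P_t=e^{t\Delta}$, and let $H(x,y,t)$ be the heat kernel. Suppose that
\begin{equation}\label{ric}
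\Ric_{ab}=\nabla^c\mathcal A_{cab}+\mathcal B_{ab},\qquad\text{and put}\quad h=|\mathcal A|+|\mathcal B|^{1/2}.
\end{equation}
Rescaling $g$ to $r^{-2}g$ replaces $h$ by $rh$. Fix $\sigma\in(0,1]$.

\begin{definition}
We say that $K(\e,r)$ holds if $\sqrt t\,(P_th^4)^{1/4}\le\e(\sqrt t/r)^\sigma$ on $M$ for $0<t\le r^2$.
\end{definition}

This condition is scale invariant, and it implies $K(\e(r'/r)^\sigma,r')$ for $r'\le r$. It holds whenever $r\sup h\le\e$. Until Lemma \ref{Lp} we assume $K(\e,1)$ with $0<\e\le\e_0$. The small constant $\e_0$ and the positive constants $c,C$ depend only on $n$ and $\sigma$.

\begin{lemma}\label{fisher}
The quantity $I(x,t)=\int|\nabla_yH|^2H^{-1}dy$ satisfies $tI\le\frac n2+C\e t^{\sigma/2}\le n$ for $t\le1$.
\end{lemma}

\begin{proof}
Put $f=\log H(x,\cdot,t)$ and $J=\int|\nabla^2f|^2H$. Since $I=-\int H\Delta f$, we have $I^2\le nJ$. Also
\[
\int|\nabla f|^4H=-\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)H,
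\]
so $\int|\nabla f|^4H\le CJ$ by Cauchy--Schwarz. The Bochner formula gives
\[
\partial_tI=-2J-2\int\Ric(\nabla f,\nabla f)H.
\]
Fix $t_1\le1$ and put $\e_1=\e t_1^{\sigma/2}$. For $t\le t_1$ we have $a:=(P_th^4(x))^{1/4}\le\e_1t^{-1/2}$. Integrating (\ref{ric}) by parts and using the inequalities of H\"older and Young,
\begin{align*}
\Big|\int\Ric(\nabla f,\nabla f)H\Big|&\le\int\big(2h|\nabla^2f||\nabla f|+h|\nabla f|^3+h^2|\nabla f|^2\big)H\\
&\le C(aJ^{3/4}+a^2J^{1/2})\le C\e_1(J+t^{-2}).
\end{align*}
Hence $z=tI$ satisfies
\[
\frac{dz}{d\log t}\le z-\frac{2-C\e_1}{n}z^2+C\e_1\qquad(t\le t_1).
\]
The positive root of the right side is at most $\frac n2+C\e_1$. If $z(t_1)$ exceeded that root, then going backwards $z$ would become infinite at a finite value of $\log t$, which is impossible.
\end{proof}

\begin{theorem}\label{gauge}
There are a smooth endomorphism $E$ of $TM$ and a smooth metric $G$ with the following properties, where $\eta=C\e$. First,
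\begin{equation}\label{E}
\Delta E+E\Ric=E-1,\qquad|E-1|\le\eta,\qquad(1-\Delta)^{-1}|\nabla E|^2\le\eta^2.
\end{equation}
Second, $(1-\eta)g\le G\le(1+\eta)g$, and every smooth function $u$ satisfies
\begin{equation}\label{boch}
\tfrac12\Delta\big(G(\nabla u,\nabla u)\big)-G(\nabla u,\nabla\Delta u)\ge(1-\eta)|\nabla^2u|^2+\big(\eta^{-1}|\nabla G|^2-\eta\big)|\nabla u|^2.
\end{equation}
All norms and derivatives here are those of $g$.
\end{theorem}

\begin{proof}
Let $\mathcal R=(1-\Delta)^{-1}=\int_0^\infty e^{-t}P_t\,dt$, acting on functions. Let $Z$ be a smooth vector field with $|Z|\le h$. For $t\le1$ we have $P_th^2\le\e^2t^{\sigma-1}$, and Lemma \ref{fisher} gives
\[
|P_t\dv Z|\le(P_th^2)^{1/2}I^{1/2}\le C\e t^{\sigma/2-1}.
\]
Using the maximum principle for $t\ge1$, we obtain
\begin{equation}\label{res}
|\mathcal R\dv Z|\le C\e,\qquad\mathcal Rh^2\le C\e^2.
\end{equation}

Let $\theta\in\{0,1\}$, and suppose that an endomorphism $F$ solves $(1-\Delta)F=(\theta+F)\Ric$. Put $m=\sup|F|$ and $W=(\theta+F)^TF$. Then $|W|\le Cm(\theta+m)$ and $|\nabla W|\le C(\theta+m)|\nabla F|$. By (\ref{ric}),
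\begin{align*}
(1-\Delta)|F|^2+2|\nabla F|^2&\le2\langle W,\Ric\rangle\\
&\le2\nabla^c(\mathcal A_{cab}W^{ab})+|\nabla F|^2+C(\theta+m)^2h^2.
\end{align*}
Applying $\mathcal R$ and (\ref{res}) gives
\[
|F|^2+\mathcal R|\nabla F|^2\le C\e m(\theta+m)+C\e^2(\theta+m)^2.
\]
For $\theta=0$ this forces $F=0$. The self-adjoint elliptic operator $F\mapsto(1-\Delta)F-F\Ric$ is therefore invertible, so there is a solution for $\theta=1$. It satisfies $m\le C\e$ and $q:=\mathcal R|\nabla F|^2\le C_1\e^2$. Thus $E=1+F$ satisfies (\ref{E}).

Next put $z=1-q/(2C_1\e^2)\in[\frac12,1]$, $j=1+\e z^2$ and $\beta=|\nabla E|+|\nabla j|$. Since $\Delta q=q-|\nabla E|^2$ and $|\nabla j|\le2\e|\nabla z|$,
\[
\tfrac12\Delta j=\e|\nabla z|^2+\e z\Delta z\ge c\e^{-1}\beta^2-\e.
\]
Define $G(X,Y)=j\langle EX,EY\rangle$, so that $|\nabla G|\le C\beta$. Let $\xi=E\nabla u$. By (\ref{E}) and the identity $\Delta\nabla u=\nabla\Delta u+\Ric(\nabla u)$, the curvature cancels in $\Delta\xi$:
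\begin{equation}\label{xi}
\Delta\xi=E\nabla\Delta u+2(\nabla_cE)\nabla^c\nabla u+(E-1)\nabla u.
\end{equation}
The left side of (\ref{boch}) equals
\[
j|\nabla\xi|^2+j\langle\xi,\Delta\xi-E\nabla\Delta u\rangle+2\langle\nabla_{\nabla j}\xi,\xi\rangle+\tfrac12|\xi|^2\Delta j.
\]
Since $\nabla\xi=E\nabla^2u+O(\beta|\nabla u|)$, this is at least
\[
(1-C\e)|\nabla^2u|^2-C\beta|\nabla u||\nabla^2u|+(c\e^{-1}\beta^2-C\beta^2-C\e)|\nabla u|^2.
\]
Finally, $C\beta|\nabla u||\nabla^2u|\le\frac c2\e^{-1}\beta^2|\nabla u|^2+C\e|\nabla^2u|^2$, and (\ref{boch}) follows.
\end{proof}

\section{Heat kernels}\label{sH}

\begin{lemma}
Let $f$ be Lipschitz, $t>0$ and $\lambda=e^{C\eta(1+t)}$. Then
\begin{gather}
|\nabla P_tf|^2+2\int_0^tP_s|\nabla^2P_{t-s}f|^2ds\le\lambda P_t|\nabla f|^2,\label{grad}\\
2t\lambda^{-1}|\nabla P_tf|^2\le P_tf^2-(P_tf)^2\le2t\lambda P_t|\nabla f|^2.\label{var}
\end{gather}
\end{lemma}

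\begin{proof}
We may assume $f$ smooth. By (\ref{boch}), the function $\Phi(s)=P_s\big(G(\nabla P_{t-s}f,\nabla P_{t-s}f)\big)$ satisfies $\Phi'\ge2(1-\eta)P_s|\nabla^2P_{t-s}f|^2-4\eta\Phi$. Integration gives (\ref{grad}). Then (\ref{var}) follows from the identity $P_tf^2-(P_tf)^2=2\int_0^tP_s|\nabla P_{t-s}f|^2ds$.
\end{proof}

\begin{theorem}\label{heat}
On $M$, and on every Riemannian cover of $M$,
\begin{gather}
H(x,z,s)\le(t/s)^{3n}e^{d(x,y)^2/(t-s)}H(y,z,t)\qquad(0<s<t\le4),\label{har}\\
V(x,2r)\le CV(x,r)\qquad(r\le1),\label{dbl}\\
ce^{-Cd(x,y)^2/t}\le V(x,\sqrt t)\,H(x,y,t)\le Ce^{-cd(x,y)^2/t}\qquad(t\le1).\label{gau}
\end{gather}
\end{theorem}

\begin{proof}
The metric $G$ and the pointwise inequality (\ref{boch}) lift to covers. Let $u=a+P_t\phi$ with $a>0$ and $0\le\phi\in C_c^\infty$. Put
\[
f=\log u,\qquad\mathcal L=\Delta+2\nabla f\cdot\nabla-\partial_t,\qquad\Theta=\tfrac12G(\nabla f,\nabla f)-\partial_tf.
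\]
Since $\partial_tf=\Delta f+|\nabla f|^2$, we have $\mathcal L\partial_tf=0$, and
\begin{align*}
\mathcal L\Theta&=\tfrac12\Delta\big(G(\nabla f,\nabla f)\big)-G(\nabla f,\nabla\Delta f)+(\nabla_{\nabla f}G)(\nabla f,\nabla f)\\
&\ge\tfrac1{2n}(\Delta f)^2-\eta|\nabla f|^4-\eta.
\end{align*}
Here the term $\eta^{-1}|\nabla G|^2|\nabla f|^2$ in (\ref{boch}) has been used to absorb the cubic term. Where $\Theta>0$ we have $-\Delta f\ge\Theta+\frac14|\nabla f|^2$, so $\mathcal L\Theta\ge\Theta^2/2n-\eta$ once $\eta\le1/(32n)$.

If $t\Theta$ is positive somewhere for $t\le4$, it attains a positive maximum. (A non-compact cover has bounded geometry, so $\Theta\to0$ at infinity.) At the maximum $t\mathcal L\Theta\le\Theta$, which gives $t\Theta\le3n$. Thus
\[
\tfrac14|\nabla f|^2-\partial_tf\le3n/t.
\]
By approximation this holds for $u=H$. Integrating along geodesics gives (\ref{har}), and integrating against $H$ gives $I\le12n/t$.

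It follows that $\partial_t\int d(x,y)H\,dy\le I^{1/2}$, so $\int d(x,y)H\,dy\le b\sqrt t$ for some $b=b(n)\ge1$. For $t=(r/2b)^2$, at least half the mass of $H(x,\cdot,t)$ lies in $B(x,r)$. Two applications of (\ref{har}) now give
\[
\frac c{V(x,r)}\le H(x,x,2t)\le\frac C{V(x,2r)}\int_{B(x,2r)}H(x,y,3t)\,dy\le\frac C{V(x,2r)}.
\]
This proves (\ref{dbl}) and, with (\ref{har}), the lower bound in (\ref{gau}).

For the upper bound, let $B_1,B_2$ be the balls of radius $\sqrt t$ about $x,y$. By (\ref{har}), $H(x,y,t)$ is at most $C$ times the mean of $H(\cdot,\cdot,3t)$ over $B_1\times B_2$. On any complete manifold this mean is at most $(|B_1||B_2|)^{-1/2}e^{-d(B_1,B_2)^2/12t}$, by the Davies--Gaffney inequality \cite{Da}. Chaining (\ref{dbl}) along a geodesic gives $|B_2|\ge e^{-C(1+d(x,y)/\sqrt t)}|B_1|$, which completes the proof.
\end{proof}

Define the entropy
\[
N(x,t)=-\int H\log H\,dy-\frac n2\log(4\pi et).
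\]
It extends continuously to $t=0$ with $N(x,0)=0$.

\begin{corollary}
For $0\le s\le t\le1$ and $0<r\le R\le1$,
\begin{equation}\label{ent}
N(x,t)\le N(x,s)+C\e,\qquad\frac{V(x,R)}{R^n}\le C\frac{V(x,r)}{r^n},\qquad V(x,r)\le Cr^n.
\end{equation}
\end{corollary}

\begin{proof}
By Lemma \ref{fisher}, $\partial_tN=I-n/2t\le C\e t^{\sigma/2-1}$. By (\ref{gau}), $N(x,r^2)$ differs from $\log(V(x,r)/r^n)$ by at most $C$.
\end{proof}

We now drop the standing assumption and derive it from an integral bound. From here on $n<p<\infty$ and $\sigma=1-n/p$.

\begin{lemma}\label{Lp}
There is $C_2=C_2(n,p)$ with the following property. Suppose $V(x,r)\ge vr^n$ for all $x$ and $r\le r_0$, and $C_2v^{-1/p}r_0^\sigma\|h\|_{L^p}<\e_0$. Then $K(\e_0,r_0)$ holds.
\end{lemma}

\begin{proof}
Let $\Phi(r)$ be the supremum of $t^{n/2p}(P_th^4)^{1/4}$ over $M\times(0,r^2]$. It is continuous and tends to $0$ with $r$. Condition $K(\e_0,r)$ says that $r^\sigma\Phi(r)\le\e_0$. If this holds for some $r\le r_0$, then (\ref{gau}) gives $H\le Cv^{-1}t^{-n/2}$ for $t\le r^2$. Since $(P_th^4)^{1/4}\le(P_th^p)^{1/p}$, we get $\Phi(r)\le C_2v^{-1/p}\|h\|_{L^p}$, and so $r^\sigma\Phi(r)<\e_0$. By continuity the condition holds up to $r_0$.
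\end{proof}

\section{Limit spaces}\label{sL}

\begin{definition}
A sequence of pointed closed oriented $n$-manifolds $(M_i,g_i,x_i)$ satisfying (\ref{ric}) is \emph{vanishing} if:
\begin{enumerate}
\item $K(\e_i,R_i)$ holds, with $\e_i\to0$ and $R_i\to\infty$;
\item there is $v>0$ with $V(x,r)\ge vr^n$ for all $i$, all $x\in M_i$ and all $r\le1$;
\item $\sup_x\|h_i\|_{L^p(B(x,1))}\to0$.
\end{enumerate}
A \emph{model} is a pointed measured Gromov--Hausdorff limit $(Y,d,\mu)$ of a vanishing sequence, taken with the Riemannian measures.
\end{definition}

Constants may now depend on $v$, and we pass to subsequences freely. Along a vanishing sequence, the estimates of Section \ref{sH} hold on any fixed range of scales for large $i$, and $\lambda\to1$. In particular, limits exist.

A sequence remains vanishing if we move the base points, or rescale $g_i$ to $r_i^{-2}g_i$ with $r_i$ bounded. By a diagonal argument, tangent spaces of models are models. By Lemma \ref{Lp}, a sequence as in Theorem \ref{D} becomes vanishing when rescaled by any $r_i\to0$.

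We realize the convergence inside a proper metric space $\mathcal Z$. The notation $\lip$, $\lip_a$, $\Ch$ is explained in the Appendix.

\begin{theorem}\label{rcd}
Every model is an $\RCD(0,n)$ space. The heat kernels and entropies of the $M_i$ converge locally uniformly to those of the model.
\end{theorem}

\begin{proof}
For $t$ in a compact subset of $(0,\infty)$, the kernels $H_i$ are uniformly bounded by (\ref{gau}). So are their gradients, by (\ref{var}), and their time derivatives of each order, by the spectral theorem. They therefore converge locally uniformly, with their time derivatives, to a kernel $H$ on $Y$. The Gaussian bound controls all tails. Hence $H$ defines a strongly continuous symmetric Markov semigroup $P_t$, the entropies converge, and $P^i_tf\to P_tf$ locally uniformly for continuous $f$ of polynomial growth on $\mathcal Z$.

Let $\mathcal E(f)=\sup_{t>0}t^{-1}\langle f-P_tf,f\rangle$ be the Dirichlet form of $P_t$. We show that $\mathcal E=\Ch$. Let $f$ be Lipschitz with bounded support on $Y$, and extend it to $\mathcal Z$ by Theorem \ref{mms}(2). The function $\lip_af$ is upper semicontinuous on $\mathcal Z$ and bounds $|\nabla f|$ on $M_i$. Thus
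\[
t^{-1}\langle f-P_tf,f\rangle\le\limsup_i\int_{M_i}|\nabla f|^2\le\int_Y(\lip_af)^2d\mu,
\]
and $\mathcal E\le\Ch$ by relaxation.

Conversely, since the spaces are geodesic, the first inequality in (\ref{var}) passes to the limit as $2t(\lip P_tf)^2\le P_tf^2-(P_tf)^2$. Integrating gives
\[
\Ch(P_tf)\le(2t)^{-1}\langle f-P_{2t}f,f\rangle.
\]
By lower semicontinuity this extends to all $f\in L^2$, and letting $t\to0$ gives $\Ch\le\mathcal E$. So $\Ch$ is quadratic and $P_t$ is its heat flow.

On $M_i$ we have $P_s|\nabla^2P_{t-s}f|^2\ge(\Delta P_tf)^2/n$. Hence (\ref{grad}) passes to the limit as
\[
(\lip P_tf)^2+\frac{2t}n(\Delta P_tf)^2\le P_t\big((\lip_af)^2\big).
\]
The operators $P_t:L^1\to L^\infty$ and $P_t,\Delta P_t:L^2\to L^\infty$ are bounded. So, by Theorem \ref{mms}(1), the same inequality holds everywhere for each $f\in W^{1,2}$, with $|Df|$ in place of $\lip_af$. In particular, if $|Df|\le1$, then every $P_tf$ is $1$-Lipschitz, and so $f$ has a $1$-Lipschitz representative. Theorem \ref{mms}(3) now applies.
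\end{proof}

\begin{lemma}\label{split}
Suppose a vanishing sequence converges to a metric measure product $\R^k\times W$, with projection $\pi$ to $\R^k$. Then there are smooth maps $u_i:M_i\to\R^k$ with $|\nabla u_i|\le C$ and $\sup(|\Delta u_i|+|\nabla\Delta u_i|)\to0$, such that, locally uniformly,
\begin{equation}\label{sp}
u_i\to\pi,\qquad P_1\Big(|\nabla^2u_i|^2+\sum_{a,b}\big|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta^{ab}\big|\Big)\to0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $L\ge1$. For a unit vector $e\in\R^k$, let $b_e$ be a $1$-Lipschitz extension of $e\cdot\pi$ to $\mathcal Z$, and put $f_{e,t}=P_tb_e$ on $M_i$. Since $P_t\pi=\pi$ on the limit, $f_{e,t}\to e\cdot\pi$. Hence $|\nabla f_{e,4L}|(z_i)\ge1-o(1)$ at some $z_i\in B(x_i,2)$. For $t\le4L$, (\ref{grad}) then gives $|\nabla f_{e,t}|\le1+o(1)$ everywhere, and
\[
P_{4L-t}|\nabla f_{e,t}|^2(z_i)\ge1-o(1),\qquad\int_0^{4L}P_{4L-t}|\nabla^2f_{e,t}|^2(z_i)\,dt\to0.
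\]
By (\ref{har}),
\[
\int_{L/2}^LP_2\Big(|\nabla^2f_{e,t}|^2+\big||\nabla f_{e,t}|^2-1\big|\Big)(x_i)\,dt\to0.
\]
Choose $t_i\in[L/2,L]$ at which the integrand tends to zero for each of the vectors $e_a$ and $(e_a+e_b)/\sqrt2$, $a\ne b$. Set $u_i^a=f_{e_a,t_i}$. The function $b_e-\sum_a(e\cdot e_a)b_{e_a}$ vanishes on the limit, so $\nabla(f_{e,t_i}-e\cdot u_i)\to0$ locally uniformly by (\ref{var}). Polarization and (\ref{har}) give (\ref{sp}).

Finally, $|\Delta P_tb_e|\le I^{1/2}\le Ct^{-1/2}$, and then $|\nabla\Delta P_tb_e|\le C/t$ by (\ref{var}). It remains to let $L\to\infty$ sufficiently slowly with $i$.
\end{proof}

\begin{lemma}\label{deg}
Every model has $\mu=\mathcal H^n$. The half-space $\R^{n-1}\times[0,\infty)$ is not a model.
\end{lemma}

\begin{proof}
Suppose first that the model is $\R^n$ with $\theta$ times Lebesgue measure. Its entropy is $\log\theta$, so $0<\theta\le1$ by (\ref{ent}). Take $u_i$ from Lemma \ref{split} with $k=n$, and let $J_i=\det du_i$. Then $|J_i|\to1$ in mean and $|\nabla J_i|\le C|\nabla^2u_i|$. By (\ref{var}), after a choice of orientations, $P_1|J_i-1|(x_i)\to0$. For $\chi\in C_c^\infty(B(0,\frac12))$ with integral one,
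\[
\deg(u_i,B(x_i,1),0)=\int_{B(x_i,1)}\chi(u_i)J_i\longrightarrow\theta.
\]
Thus $\theta$ is an integer, and $\theta=1$. By homotopy invariance, any continuous maps that converge locally uniformly to the identity eventually have local degree $\pm1$.

A general model has $\mu(B(y,r))\le Cr^n$. By Theorem \ref{mms}(5), $\mu=\theta\mathcal H^n$, and at almost every $y$ the tangent space is $\R^n$ with $\theta(y)$ times Lebesgue measure. This tangent space is a model, so $\theta(y)=1$.

Suppose now that the half-space is a model, with base point $0$. Extend its inclusion to a Lipschitz map $b:\mathcal Z\to\R^n$. Let $L_i\to\infty$ slowly, and choose $x_i'\in M_i$ at distance $o(1)$ from $L_ie_n$. Then $(M_i,x_i')\to\R^n$. By the first paragraph and excision, $\deg(b,B(x_i,2L_i),L_ie_n)=\pm1$. The segment from $L_ie_n$ to $-e_n$ avoids the image of the boundary of this ball, so the degree at $-e_n$ is also $\pm1$. But $-e_n$ is not in the image of the ball, a contradiction.
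\end{proof}

Let $\rho$ be the $W^{1,p}$ harmonic radius defined in the Appendix. It is $1$-Lipschitz, so along a convergent sequence it has a limit with values in $[0,\infty]$, again denoted $\rho$. Theorem \ref{harm} describes the convergence on $\{\rho>0\}$.

\begin{lemma}\label{strong}
In Theorem \ref{harm}, suppose that $h_i$ is locally bounded in $L^p$ and tends to zero locally in $L^q$, where $n<q\le p$. Then $g_i\to g$ strongly in $W^{1,q}_{loc}$ in the harmonic charts, and $g$ is smooth and Ricci-flat.
\end{lemma}

\begin{proof}
In harmonic coordinates, $-2\Ric_{ab}=g^{cd}\partial_c\partial_dg_{ab}+O(|\partial g|^2)$. So (\ref{ric}) for $g_i$ takes the form
\[
\partial_c\big(g^{cd}\partial_dg_{ab}+2g^{cd}\mathcal A_{dab}\big)=O(|\partial g|^2+h^2).
\]
The right side is bounded in $L^{p/2}$, which embeds compactly in $W^{-1,p}$ because $p>n$. The coefficients converge in $C^\alpha$, and $\mathcal A_i\to0$ in $L^q$. Hence $\partial_c(g_i^{cd}\partial_d(g_i-g)_{ab})\to0$ in $W^{-1,q}$, and the interior $W^{1,q}$ estimate gives strong convergence. The quadratic terms therefore converge, so $g$ solves $\Ric=0$ weakly in harmonic coordinates. Since $q>n$, elliptic regularity shows that $g$ is smooth.
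\end{proof}

\begin{theorem}\label{eps}
If a vanishing sequence converges to $\R^n$, then $\rho(x_i)\to\infty$.
\end{theorem}

\begin{proof}
Suppose $\rho(x_i)\le R$. The entropy of the limit is zero by Lemma \ref{deg}. Choose $L_i\to\infty$ so slowly that $L_i\le R_i^2$ and $N(\cdot,L_i)\to0$ uniformly on $B(x_i,2L_iR)$. Starting from $x_i$, repeatedly replace the current point $y$ by a point of $B(y,L_i\rho(y))$ where $\rho<\rho(y)/2$. The process stops at some $y_i\in B(x_i,2L_iR)$. With $r_i=\rho(y_i)\le R$, we have $\rho\ge r_i/2$ on $B(y_i,L_ir_i)$.

By Lemma \ref{strong}, $(M_i,r_i^{-2}g_i,y_i)$ converges to a complete Ricci-flat manifold $(Y,y)$. By (\ref{ent}), $N(y,t)=0$ for all $t$. On $Y$, the Laplacian comparison and the Cheeger--Yau heat kernel comparison give
\[
\int d^2H\le2nt,\qquad H\ge(4\pi t)^{-n/2}e^{-d^2/4t}.
\]
These imply $N\le0$, with equality only if $H$ equals this Gaussian. The Gaussian then has mass one, which forces equality in Bishop's inequality. So $Y=\R^n$.

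Now solve the Dirichlet problem for the rescaled metrics on a large Euclidean ball, with the coordinate functions as boundary data. The solutions converge to the coordinate functions. In each harmonic chart they satisfy $g^{cd}\partial_c\partial_du=0$, so the convergence is in $C^2_{loc}$ by Schauder estimates. On any smaller ball they are therefore harmonic coordinates, in which the metric tends to $\delta_{ab}$ in $W^{1,p}$ by Lemma \ref{strong}. This contradicts the fact that the rescaled harmonic radius at $y_i$ is $1$.
\end{proof}

Call a point of a model \emph{regular} if some tangent space there is $\R^n$, and \emph{singular} otherwise. Theorem \ref{eps} and a diagonal argument show that the regular set is exactly $\{\rho>0\}$. It is a smooth Ricci-flat manifold of full measure. It is orientable, since its relatively compact open subsets embed in the $M_i$.

\section{Singular set}\label{sS}

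Let $k=n-2$, and suppose that a vanishing sequence converges to $\R^k\times W$, with base point in $\{0\}\times W$. Take $u=u_i$ from Lemma \ref{split}, and take $E,G$ from Theorem \ref{gauge}, so that $\eta\to0$. We usually omit the index $i$. Put
\[
\omega=E\nabla u^1\wedge\dots\wedge E\nabla u^k,\qquad w=|\omega|.
\]
By (\ref{xi}),
\[
|\Delta\omega|+|\nabla\omega|^2\le C(|\nabla E|^2+|\nabla^2u|^2)+o(1).
\]
By (\ref{E}) and (\ref{har}), $P_1|\nabla E|^2\to0$ uniformly. Kato's inequality gives $\Delta w\ge-|\Delta\omega|$ as distributions. So $\Delta w$ is a measure, and its total variation satisfies $\nu\le\Delta w+2|\Delta\omega|$. Also $|P_1\Delta w|\le C(P_1|\nabla w|^2)^{1/2}$ by Lemma \ref{fisher}. Hence $P_1\nu\to0$ locally uniformly, by (\ref{sp}). Choose $\delta=\delta_i\to0$ such that
\begin{equation}\label{nu}
\sup_{B(x_i,3)}P_1\nu\le\delta^2,\qquad\nu(B(x_i,3))\le\delta^2.
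\end{equation}

For $x\in\bar B(x_i,2)$ define
\[
m(t)=P_tw(x),\qquad Q^{ab}(t)=P_t\big(G(\nabla u^a,\nabla u^b)\big)(x).
\]
Then $m(1)\to1$, $Q(1)\to1$ and $Q\le C$. For $0<s\le1$, call $(x,s)$ \emph{good} if $tP_t\nu(x)\le\delta m(t)$ for all $t\in[s,1]$. In that case
\begin{equation}\label{m}
|tm'(t)|\le\delta m(t),\qquad m(t)\ge\tfrac12t^\delta\qquad(s\le t\le1).
\end{equation}

\begin{lemma}\label{trans}
Along any sequence of good pairs $(x,s)$, we have $\det Q(s)=(1+o(1))m(s)^2$ and $|Q(s)^{-1}|\le Cs^{-2\delta}$. For a unit vector $e\in\R^k$, the function $f=e\cdot Q(s)^{-1/2}u$ satisfies
\begin{equation}\label{growth}
|\nabla f|^2(y)\le C\big(1+d(x,y)^2/s\big)^{2\delta}\qquad(y\in M_i).
\end{equation}
If moreover $s\to0$, then the mean of $\big||\nabla f|^2-1\big|$ over $B(x,R\sqrt s)$ tends to zero for each fixed $R$.
\end{lemma}

\begin{proof}
The sequences below are arbitrary, so all errors $o(1)$ are uniform.

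\emph{Step 1. For any $t=t_i\in[s,1]$, $w/m(t)\to1$ in probability for the measure $H(x,y,t)dy$.}
If $t$ is bounded away from zero, this follows from (\ref{sp}) and (\ref{har}). Suppose $t\to0$, and fix a large $L$. By goodness and (\ref{m}),
\[
P_t|w-P_{Lt}w|(x)\le\int_t^{(L+1)t}P_\tau\nu(x)\,d\tau=o(1)\,m(t).
\]
For $d(x,y)^2\le L^{1/4}t$, use (\ref{har}) to compare $P_{Lt}w(y)$ with $m((L\pm L^{1/2})t)$. With (\ref{m}) this gives
\[
P_{Lt}w(y)=\big(1+O(L^{-1/4})+o(1)\big)m(t).
\]
The remaining points $y$ have probability $O(L^{-1/4})$ by (\ref{gau}). Letting $L\to\infty$ proves the claim.

\emph{Step 2. The function $\gamma=\log\det Q-2\log m$ tends to zero uniformly on $[s,1]$.}
Pointwise, $\det G(\nabla u^a,\nabla u^b)=(1+o(1))w^2$. The function $\det^{1/k}$ is concave on non-negative matrices, so Jensen's inequality and Step 1 give
\[
(\det Q)^{1/k}\ge(1-o(1))P_t(w^{2/k})(x)\ge(1-o(1))m^{2/k}.
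\]
Thus $\gamma\ge-o(1)$. Since $Q\le C$, (\ref{m}) gives $|Q(t)^{-1}|\le Ct^{-2\delta}$.

Apply (\ref{boch}) to linear combinations of the $u^a$. As matrices,
\begin{equation}\label{mat}
\Delta\big(G(\nabla u^a,\nabla u^b)\big)\ge\langle\nabla^2u^a,\nabla^2u^b\rangle-o(1)\,\mathrm{id}.
\end{equation}
Together with (\ref{m}), this gives
\[
t\gamma'(t)\ge\mathcal D(t)-o(1),\qquad\text{where}\quad\mathcal D(t)=tP_t\big|\nabla^2(Q(t)^{-1/2}u)\big|^2(x).
\]
Let $t$ be a maximum point of $\gamma$ on $[s,1]$. If $t=1$, then $\gamma(t)=o(1)$. Otherwise $\gamma'(t)\le0$, so $\mathcal D(t)=o(1)$. For each unit $e$, the function $\phi=|\nabla(e\cdot Q(t)^{-1/2}u)|$ has $P_t\phi^2(x)=1+o(1)$, and its variance is at most $C\mathcal D(t)$ by (\ref{var}). So $\phi\to1$ in probability. By polarization, $w/\sqrt{\det Q(t)}\to1$ in probability. Comparison with Step 1 gives $\gamma(t)=o(1)$.

\emph{Step 3. Gradient bounds.}
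By (\ref{mat}), $Q'\ge-o(1)t^{-2\delta}Q$. So the eigenvalues of $Q(s)^{-1/2}Q(t)Q(s)^{-1/2}$ are at least $1-o(1)$. By Step 2 and (\ref{m}), their product is at most $(1+o(1))(t/s)^{2\delta}$. Hence $\Gamma=G(\nabla f,\nabla f)$ satisfies
\[
P_s\Gamma(x)=1,\qquad P_t\Gamma(x)\le(1+o(1))(t/s)^{2\delta}\quad(s\le t\le1).
\]
Also, by (\ref{mat}), for all $y$ and $\tau>0$,
\[
\Gamma(y)\le P_\tau\Gamma(y)+o(1)\,\tau s^{-2\delta}.
\]
If $d(x,y)\le1$, take $t=\max(s,d(x,y)^2)$ and $\tau=t/2$. Then (\ref{har}) gives (\ref{growth}). If $d(x,y)\ge1$, then (\ref{growth}) follows from $|\nabla u|\le C$.

If $s\to0$, take instead $\tau=Ls$ and $t=(L+L^{1/2})s$. This gives $\Gamma(y)\le1+O(L^{-1/4})+o(1)$ for $d(x,y)^2\le L^{1/4}s$. So $\Gamma\le1+o(1)$ on $B(x,R\sqrt s)$ for each $R$. Since $P_s\Gamma(x)=1$, and (\ref{growth}) and (\ref{gau}) control the tails, the last assertion follows.
\end{proof}

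\begin{lemma}\label{slice}
There are $z_i\to0$ in $\R^k$ such that $(x,s)$ is good for all $x\in u^{-1}(z_i)\cap\bar B(x_i,2)$ and all $s\in(0,1]$.
\end{lemma}

\begin{proof}
Call $x\in\bar B(x_i,2)$ bad if some pair $(x,s)$ is not good. By (\ref{nu}) and continuity, there is then a good pair $(x,s)$ with $sP_s\nu(x)=\delta m(s)$. We claim that, for a small fixed $c_1>0$, some $r\in[\sqrt s,1]$ satisfies
\[
\nu(B(x,r))\ge c_1\delta r^km(r^2).
\]
Suppose not. Estimate $P_s\nu(x)$ on $B(x,\frac12)$ by summing (\ref{gau}) over dyadic annuli and using (\ref{m}). Outside this ball, $H(x,\cdot,s)\le CH(x,\cdot,1)$, by (\ref{gau}) for small $s$ and by (\ref{har}) otherwise. Since $k=n-2$, we obtain
\[
sP_s\nu(x)\le Cc_1\delta m(s)+Cs\delta^2<\delta m(s),
\]
which is a contradiction.

The pair $(x,r^2)$ is good, so Lemma \ref{trans} bounds the Lebesgue measure of the image of $B(x,5r)$:
\[
|u(B(x,5r))|\le Cr^k\sqrt{\det Q(r^2)}\le Cr^km(r^2)\le C\delta^{-1}\nu(B(x,r)).
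\]
By the Vitali covering lemma and (\ref{nu}), the image of the bad set has measure at most $C\delta$. We can therefore choose $z_i\to0$ outside it.
\end{proof}

\begin{theorem}\label{four}
The singular set of every model has Hausdorff dimension at most $n-4$.
\end{theorem}

\begin{proof}
By Lemma \ref{deg} and Theorem \ref{mms}(6), it suffices to show that no non-Euclidean model is a cone $Y=\R^\ell\times C(\Sigma)$ with $\ell\ge n-3$. Suppose there is one, and take $\ell$ maximal. Tangent spaces away from $\R^\ell\times\{o\}$, where $o$ is the vertex, are cones that split off $\R^{\ell+1}$. So the singular set of $Y$ is exactly $\R^\ell\times\{o\}$. The unit ball about the vertex has volume less than $\omega_n$, and in particular $\ell<n$.

If $\ell=n-1$, each point of $\Sigma$ contributes a half-space. So $\Sigma$ is a single point, contrary to Lemma \ref{deg}. If $\ell=n-3$, then $\Sigma$ is a closed orientable surface of curvature $1$, since the regular set is Ricci-flat and orientable. Thus $\Sigma$ contains a round sphere, contrary to the volume bound.

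There remains the case $\ell=k=n-2$. We use the following observation twice. Suppose that continuous maps $u_i$ converge locally uniformly to the projection of a model $\R^k\times W$, and $z_i\to0$. Then every point $(0,q)$ is a limit of points of $u_i^{-1}(z_i)$. Indeed, if $(0,q)$ is regular, a small closed disc in $\R^k\times\{q\}$ about it embeds in $M_i$ by Theorem \ref{harm}. On this disc $u_i$ tends uniformly to the identity, so it takes the value $z_i$ by degree theory. Regular points are dense in $\{0\}\times W$, since the regular set has full measure and is translation invariant.

Base $Y$ at its vertex, and take $z_i$ from Lemma \ref{slice}. Let $y_i$ minimize $\rho$ on $u^{-1}(z_i)\cap\bar B(x_i,2)$, and put $r_i=\rho(y_i)$. By the observation, $r_i\to0$. Hence $y_i$ tends to the vertex, the only singular point of $\{0\}\times C(\Sigma)$.

Let $Y'$ be the limit of $(M_i,r_i^{-2}g_i,y_i)$. It has Euclidean volume growth. With $Q$ computed at $y_i$, put
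\[
U_i=r_i^{-1}Q(r_i^2)^{-1/2}(u-z_i).
\]
Lemma \ref{trans} applies to $(y_i,r_i^2)$. In the rescaled metrics it shows that $\sup|\Delta U_i|\to0$, that the $U_i$ have uniformly polynomial growth and converge to a map $U$, and that $|\nabla(e\cdot U_i)|^2\to1$ locally in mean for each unit $e$. Passing to the limit in
\[
P_tf-f=\int_0^tP_\tau\Delta f\,d\tau,\qquad P_tf^2-f^2=2\int_0^tP_\tau\big(|\nabla f|^2+f\Delta f\big)d\tau,
\]
we find that $f=e\cdot U$ satisfies $P_tf=f$ and $P_tf^2=f^2+2t$. So $\Delta f=0$ and $|Df|=1$. By Theorem \ref{mms}(4), $Y'=\R^k\times W'$ and $U$ is the projection.

By the observation and the choice of $y_i$, we have $\rho\ge1$ on $\{0\}\times W'$. Hence every point of $Y'$ is regular. Thus $W'$ is a complete flat surface with quadratic area growth, and $Y'=\R^n$. But $\rho=1$ at the base point, contrary to Theorem \ref{eps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
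By Lemma \ref{Lp}, $K(\e_0,r_0)$ holds with $r_0$ independent of $i$. So (\ref{dbl}) and Gromov's theorem give a compact limit $X$. Put $S=\{\rho=0\}$. Theorem \ref{harm} gives the convergence on $X\setminus S$.

Suppose that $\mathcal H^a(S)>0$ for some $a>n-4$. By the density theorem for Hausdorff content, there are $x\in S$ and $r_j\to0$ with $\mathcal H^a_\infty(S\cap\bar B(x,r_j))\ge cr_j^a$. The spaces $(X,r_j^{-1}d,x)$ converge to a model $Y$. By Theorem \ref{eps} and a diagonal argument, the rescaled sets converge to a compact subset of the singular set of $Y$. Hausdorff content is upper semicontinuous under such convergence, so this contradicts Theorem \ref{four}.

Finally, by (\ref{ent}) the limit measure is at most $Cr^n$ on small balls, so it gives no mass to $S$. Hence the volumes converge.
\end{proof}

\begin{remark}
On a K\"ahler manifold, the complex Hessian of a function $f$ is the divergence of a tensor bounded by $C|\nabla f|$. Perelman's estimates \cite{ST} therefore place the time slices of the normalized K\"ahler--Ricci flow on a Fano manifold within Theorem \ref{D}. This recovers, in the weaker $W^{1,p}$ topology, the codimension four compactness of Chen--Wang \cite{CW} and Bamler \cite{Ba}.
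\end{remark}

\section{$G_2$-manifolds}\label{s2}

A $G_2$-structure determines a metric, an orientation, a spin structure, and a unit spinor $s$ up to sign. As in \cite{Gr}, its torsion is given by $\nabla_Xs=T_X\cdot s$, so that $|\nabla s|=|T|$.

\begin{lemma}\label{g2}
The metric of a $G_2$-structure satisfies (\ref{ric}) with $h\le C|T|$, where $C$ is universal.
\end{lemma}

\begin{proof}
The spinor curvature satisfies $\frac12\Ric(X)\cdot s=\sum_ce_c\cdot R(e_c,X)s$. Pairing with $e_b\cdot s$ gives
\[
\Ric_{ab}=2\sum_c\langle e_c\cdot(\nabla_c\nabla_as-\nabla_a\nabla_cs),e_b\cdot s\rangle.
\]
Put
\[
\mathcal A_{cab}=2\langle e_c\cdot\nabla_as,e_b\cdot s\rangle-2g_{ca}\sum_d\langle e_d\cdot\nabla_ds,e_b\cdot s\rangle.
\]
Then $\mathcal A$ is linear in $\nabla s$, and $\Ric_{ab}-\nabla^c\mathcal A_{cab}$ is quadratic in $\nabla s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
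By Lemma \ref{g2}, Theorem \ref{D} applies. In the harmonic charts, $|\partial\varphi_i|\le C(|T_i|+|\partial g_i|)$, so $\varphi_i$ is bounded in $W^{1,p}$. A subsequence converges weakly in $W^{1,p}_{loc}$ and in $C^\alpha_{loc}$. Since $g$ is non-degenerate, the limit $\varphi$ is a $G_2$-structure with metric $g$.

In a chart, $T$ is linear in $\partial\varphi$, with coefficients that depend smoothly on $\varphi$. So $T_i$ converges weakly to the torsion of $\varphi$. If $T_i\to0$ in $L^1$, then also in $L^q$ for $7<q<p$, by interpolation. Then $g$ is smooth by Lemma \ref{strong}, and $\varphi$ is parallel, hence smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume $\Lambda>0$. By Lemma \ref{g2}, $K(\e_0,r_0)$ holds with $\sigma=1$ and $r_0=c/\Lambda$. So (\ref{ent}) gives the volume comparison for $R\le r_0$. For $R\ge r_0$, a covering argument with (\ref{dbl}) gives $V(x,R+r_0)\le CV(x,R)$, and iteration gives the general case. Precompactness follows from Gromov's theorem. If the diameter is bounded, the comparison also bounds the total volume above, and turns a lower bound for it into a bound $V(x,r)\ge vr^7$ for $r\le1$. So Theorem \ref{A} applies.

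For the last statement, rescale so that $r_0=1$. By (\ref{dbl}) on the universal cover, each ball of radius $4$ there is covered by a universal number of unit balls. The group $\pi_1(M)$ is generated by the elements that move a given point by at most $2\diam M$. If $\Lambda\diam M$ is small enough, Theorem \ref{bgt} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $p=8$. We first claim that there are $\kappa,r_0>0$ for which the first two hypotheses imply $\rho\ge r_0$. Otherwise there is a sequence with $\kappa_i\to0$ and $\rho(x_i)\to0$. It is vanishing by Lemma \ref{g2} and Theorem \ref{B}. In its limit, the unit ball about the base point has volume at least $\omega_7$. By Theorem \ref{mms}(6) the base point is regular, contrary to $\rho=0$ there.

Fix this $\kappa$. If the theorem fails for some $D$ and $\e$, there are counterexamples with $\|T_i\|_{L^2}\to0$. Theorem \ref{A} applies to them with $S=\emptyset$. The limit is a closed manifold with a smooth torsion-free structure $\varphi$, and there are diffeomorphisms $\Phi_i:X\to M_i$ with $\Phi_i^*\varphi_i\to\varphi$ uniformly. By approximation we may take the $\Phi_i$ smooth. Then $(\Phi_i)_*\varphi$ is torsion-free and is within $\e$ of $\varphi_i$ for large $i$, a contradiction.
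\end{proof}

\begin{corollary}
Let $\varphi(t)$, $0\le t<t_*<\infty$, be a Laplacian flow of closed $G_2$-structures on a closed manifold, with $\sup|T|<\infty$. Then Theorem \ref{A} applies to $\varphi(t_i)$ for any $t_i\to t_*$.
\end{corollary}

\begin{proof}
Along the flow, $\partial_tg+2\Ric$ is bounded by $C|T|^2$ and the scalar curvature is non-positive. Under these conditions Chen's non-collapsing theorem \cite[Theorem 4.2]{Ch} gives $V(x,r)\ge vr^7$ for $r\le1$ and $t\ge t_*/2$. The logarithmic derivative of the volume form is a constant multiple of $|T|^2$ \cite{Br}. So the volume, the diameter and $\|T\|_{L^p}$ remain bounded.
\end{proof}

\begin{remark}
Lemma \ref{g2} holds for a unit spinor in any dimension. So Theorems \ref{A}--\ref{C} hold with the same proofs for $\mathrm{Spin}(7)$-, $SU(m)$- and $Sp(m)$-structures in dimension $n\ge4$, with $p>n$ and $\dim S\le n-4$.

For $G_2$-structures, the case $\ell=n-2$ of Theorem \ref{four} also has a short proof by holonomy, as in \cite{CT}. The regular part of $\R^5\times C(\Sigma)$ carries a parallel $G_2$-structure. The holonomy around a circle in $\Sigma$ fixes a $5$-plane and rotates its complement through the length of the circle. An element of $G_2$ that fixes a $5$-plane is trivial. So the length is at least $2\pi$, contrary to the volume bound.
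\end{remark}

\appendix
\section{Appendix}

For a Lipschitz function $f$ on a metric space, put
\[
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},\qquad\lip_af(x)=\lim_{r\to0}\operatorname{Lip}(f|_{B(x,r)}).
\]
The Cheeger energy $\Ch(f)=\int|Df|^2d\mu$ is the lower semicontinuous envelope in $L^2$ of $\int(\lip f)^2d\mu$. Its domain is $W^{1,2}$.

\begin{theorem}\label{mms}
Let $(Y,d,\mu)$ be a proper geodesic metric measure space with full support and at most exponential volume growth.
\begin{enumerate}
\item \cite{AGS1} Every $f\in W^{1,2}$ is an $L^2$ limit of Lipschitz functions $f_j$ with bounded support such that $\lip_af_j\to|Df|$ in $L^2$.
\item \cite{DGP} If $Y$ is a subspace of a metric space $\mathcal Z$, a Lipschitz function with bounded support on $Y$ extends to such a function on $\mathcal Z$, with the same $\lip_a$ at points of $Y$.
\item \cite{AGS2,EKS} Suppose that $\Ch$ is quadratic, that every $f\in W^{1,2}$ with $|Df|\le1$ has a $1$-Lipschitz representative, and that $|DP_tf|^2+\frac{2t}n(\Delta P_tf)^2\le P_t|Df|^2$ for all $f\in W^{1,2}$ and $t>0$. Then $Y$ is $\RCD(0,n)$.
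\item \cite{Gi,ABS} Suppose $Y$ is $\RCD(0,n)$, and $U^1,\dots,U^k$ are harmonic functions whose gradients are orthonormal almost everywhere. Then $Y$ is a metric measure product $\R^k\times W$ with projection $U$.
\item \cite[Theorem 1.12]{DPG} Suppose $Y$ is $\RCD(0,n)$ and $\mu(B(y,r))\le Cr^n$. Then $\mu=\theta\mathcal H^n$ for a function $\theta$. For almost every $y$, the spaces $(Y,d/r,\mu/r^n,y)$ converge as $r\to0$ to $\R^n$ with $\theta(y)$ times Lebesgue measure.
\item \cite[\S1]{DPG} Suppose $Y$ is $\RCD(0,n)$ and $\mu=\mathcal H^n$. Then $\mu(B(y,r))\le\omega_nr^n$, and equality implies that $B(y,r/2)$ is Euclidean. All tangent spaces are metric cones. The points at which no tangent space splits off $\R^{\ell+1}$ form a set of Hausdorff dimension at most $\ell$.
\end{enumerate}
\end{theorem}

On a closed $n$-manifold, the harmonic radius $\rho(x)$ is the supremum of those $r$ for which $B(x,r)$ has harmonic coordinates with
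\[
\tfrac12\delta_{ab}\le g_{ab}\le2\delta_{ab},\qquad r^{1-n/p}\|\partial g\|_{L^p}\le1.
\]
It is positive, finite and $1$-Lipschitz.

\begin{theorem}[\cite{AC,Pe}]\label{harm}
Let $p>n$. Suppose that closed $n$-manifolds $M_i$ converge to $X$ in the pointed Gromov--Hausdorff sense, and that their harmonic radii converge to $\rho$. Then $\{\rho>0\}$ is a manifold with a $W^{1,p}_{loc}$ metric $g$ that locally induces the distance. Along a subsequence, harmonic charts of $M_i$ converge to harmonic charts of $g$. There are embeddings $\Phi_i$ into $M_i$ of open sets exhausting $\{\rho>0\}$, which converge to the inclusion and are locally bounded in $W^{2,p}$ in these charts. Both $\Phi_i^*g_i$ and the components of $g_i$ in the charts converge to $g$, weakly in $W^{1,p}_{loc}$ and in $C^\alpha_{loc}$ for $\alpha<1-n/p$.
\end{theorem}

Convergence modulo diffeomorphisms in Theorems \ref{A} and \ref{D} refers to these embeddings.

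\begin{theorem}[{\cite[Corollary 11.17]{BGT}}]\label{bgt}
For every $L$ there is $\e>0$ with the following property. Let a group act discretely by isometries on a metric space in which every ball of radius $4$ is covered by $L$ balls of radius $1$. Then the elements that move a given point by less than $\e$ generate a virtually nilpotent subgroup.
\end{theorem}

\end{document}
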